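\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{tm}{Theorem}
\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem*{cor}{Corollary}

\newcommand{\proj}{\mathbf P}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\M}{\overline{M}}
\newcommand{\vir}{\mathit{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}

\begin{document}
\title{Virtual Localization and the Coniveau of Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\pagestyle{plain}
\setcounter{section}{-1}

\section{\bf Introduction}

We prove a lower bound for the Hodge coniveau of a Fano manifold in terms
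of its genus 0 Gromov-Witten invariants. Let $X$ be a nonsingular complex
Fano variety of dimension $n$, with $-K_X=rH$ for an ample divisor $H$.
The quantum period of $X$ is the series
$$\Pi(q)=1+\sum_{k>0} g_k q^k, \qquad
g_k=\sum_{H\cdot\beta=k}\ \int_{[\M_{0,1}(X,\beta)]^{\vir}}
\psi^{rk-2}\,\ev^*(\pt).$$
Choose a differential operator of minimal order annihilating $\Pi$:
\begin{equation}\label{ode}
\sum_{s=0}^{S} q^s P_s\Big(q\frac{d}{dq}\Big), \qquad P_s\in\Z[x],\quad P_S\neq 0 .
\end{equation}
The roots of $P_S$ are the exponents of the operator at $q=\infty$. We call
them the {\em exponents} of $X$. They are rational by a theorem of
Chen \cite{Ch}. Let $b$ be the largest of their denominators, with $b=1$ if
there are no exponents. Write $H^{i,j}=H^j(X,\Omega^i_X)$ and
$h^{i,j}=\dim H^{i,j}$. Our main result is the following.

\begin{tm}\label{main}
Let $X$ be a Fano manifold of dimension $n$ with $-K_X=rH$.
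\begin{enumerate}
\item[(a)] Suppose $h^{i,j}=0$ for all $i\neq j$ with $i+j\leq n+1-r$. Then
\begin{equation}\label{bound}
h^{i,j}=0 \quad\text{for all } i\neq j \text{ with } i<\frac{r}{b}.
\end{equation}
\item[(b)] With no hypothesis on the cohomology, $h^{i,j}=0$ for all $i\neq j$ with
$$|i-j|>n-\frac{2r}{\max(b,2)}.$$
\end{enumerate}
\end{tm}

Suppose $X$ is a complete intersection of degrees $d_1,\ldots,d_l$ in
$\proj^N$ with $r\geq 2$. Then $b=\max d_s$, and (\ref{bound}) is Deligne's
sharp bound $(N+1-\sum d_s)/\max d_s$ for the coniveau \cite{D}. Deligne's
bound is the Hodge theoretic form of the Ax-Katz theorem \cite{Ax}, \cite{Ka}.
Theorem \ref{main} shows that the role of the degree of the equations can be
played by the monodromy of the quantum differential equation. No
equations for $X$ are needed.

There are two applications. The first is an Ax-Katz congruence.

\begin{cor}
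Let $X$ satisfy the hypothesis of Theorem \ref{main}(a), and let
$c=\lceil r/b\rceil$. Suppose $X$ is defined over a number field and
$\dim H^{2i}(X)=1$ for $0\leq i<c$. Then, at every prime of good reduction,
with residue field $\F$ of order $Q$,
$$\#X(\F)\equiv 1+Q+\cdots+Q^{c-1} \pmod{Q^c}.$$
\end{cor}

The second makes no reference to Gromov-Witten theory.

\begin{tm}\label{coindex}
For each $\epsilon>0$, there is a constant $C>0$ with the following
property. Let $X$ be a Fano manifold of dimension $n$, index $r$, and coindex
$e=n+1-r\geq 1$. Suppose $X$ has the Betti numbers of $\proj^n$ outside the
middle degree. Then $h^{i,j}=0$ for all $i\neq j$ with $i<C\,r/e^{1+\epsilon}$.
\end{tm}

A hypersurface of degree $e+1\geq 3$ has coniveau exactly $\lceil r/(e+1)\rceil$,
so the power of $e$ is optimal up to $\epsilon$. The divisor $H$ is not
assumed to have sections.

These results come from a general statement about $\C^*$-localization,
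Theorem \ref{loc} of Section \ref{state}. It says that a localized virtual
class, viewed as a correspondence on a projective manifold, has eigenvalues
of positive $p$-adic valuation on the outer part of the Hodge diamond. For the
proof, the action is restricted to the $p$-th roots of unity, and the virtual class
is pushed forward to an equivariant cycle on $X^p\times X$. In Section
\ref{cyclic}, such cycles are compared with the Frobenius of
$\Ainf$-cohomology. The proof is completed in Section \ref{proof}.

In Section \ref{period}, Theorem \ref{loc} is applied to the graph space of
$X$. A nonzero Hodge number is found to force $g_k\equiv 0 \pmod p$ in a long
range of degrees $k$. In Section \ref{calc}, the recursion (\ref{ode}) is used
to limit this range, and the results above are deduced. Three technical points
are treated in the Appendices.

Every Fano manifold has coniveau at least 1 by Kodaira vanishing. The
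corresponding congruence modulo $Q$ is due to Esnault \cite{E}; see \cite{BE}
for the motivic picture. To our knowledge, higher coniveau has been obtained
before only from explicit presentations of $X$, as in \cite{D}, \cite{DV},
\cite{BFM}. Hertling, Manin, and Teleman proved that generic
semisimplicity of the even quantum cohomology forces $h^{i,j}=0$ for $i\neq j$
\cite{HMT}. Theorem \ref{main} concerns the nonsemisimple case. For complete
intersections, $n-2r/b$ is the upper Serre dimension of the residual category
computed by Kuznetsov and Perry \cite{KP}.

The virtual localization formula is due to Graber and Pandharipande
\cite{GP}, and the graph space calculation to Givental \cite{Gi}.
Rational curves with $p$ cyclically permuted markings define the quantum
Steenrod operations of Fukaya \cite{F}. Seidel and Wilkins showed that the
quantum connection determines these operations in degrees below $p$
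\cite{SW}. The closest earlier calculation is Seidel's: in \cite[\S9]{Se},
truncated quantum periods are used to compute the operation on $H^3$ of Fano
threefolds. The operations are applied to the structure of the quantum
connection in \cite{Ch}, \cite{PS}. The relation between cyclic powers and
Frobenius is basic in \cite{NS}, and prismatic cohomology is used to constrain
mod $p$ classes on complex varieties in \cite{FKW}. The new step here is
Proposition \ref{key}, which uses the algebraicity of the equivariant cycle.
Topology alone gives Theorem \ref{loc} with $(i+j)/2$ in place of $i$,
and so says nothing about Hodge numbers.

Only Hodge coniveau is bounded here. We do not construct the supports
predicted by the generalized Hodge conjecture. For $r=1$, Theorem \ref{main}
gives nothing beyond Kodaira vanishing.

\section{\bf Localization and Hodge type}\label{state}

Let $X$ be any nonsingular complex projective variety of dimension $n\geq 1$.
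A prime $p>n+1$ is {\em good} for $X$ if the following data exist:
\begin{enumerate}
\item[(1)] a finite unramified extension $K$ of $\Q_p$, with ring of integers $W$,
\item[(2)] a smooth projective $W$-scheme $\X$ with torsion free
crystalline cohomology,
\item[(3)] a field isomorphism $\C_p\cong\C$ under which $\X_{\C_p}\cong X$.
\end{enumerate}

Almost all primes are good. To see this, spread $X$ out over a smooth
$\Z$-algebra $R\subset\C$ over which the de Rham cohomology is free. For
large $p$, a closed point of characteristic $p$ lifts to a map $R\to W$. The
map is injective if \'etale coordinates are sent to algebraically independent
elements. The data (1)-(3) will be fixed whenever $p$ is good. Then
$H^*(X,\Z_p)$ is torsion free \cite[Theorem 1.1]{BMS1}.

Let $M$ be a proper Deligne-Mumford stack with a $\C^*$-action and an equivariant
perfect obstruction theory of virtual dimension $n+m$. As in \cite{GP}, we
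assume the obstruction theory is a two term complex of equivariant bundles,
and $M$ embeds equivariantly in a nonsingular Deligne-Mumford stack. We also
assume the coarse space $|M|$ is projective. Let $\iota$ be the inclusion of
the fixed components $M_s$, and let $z$ be the first Chern class of the standard
character. The formula of \cite{GP} is
\begin{equation}\label{gp}
[M]^{\vir}=\iota_*\sum_s \frac{[M_s]^{\vir}}{e(N_s^{\vir})}
\end{equation}
in rational equivariant Chow groups with $z$ inverted.

Suppose two morphisms are given:
$$f_0:M\to X,\qquad f_1:U\to X.$$
Here $f_0$ is $\C^*$-invariant, and $U\subset M$ is an open neighborhood of the
fixed locus. No invariance is required of $f_1$. Define
$\tau_l\in A_{n+l}(X\times X)_\Q$ by
\begin{equation}\label{tau}
(f_1,f_0)_*\sum_s \frac{[M_s]^{\vir}}{e(N_s^{\vir})}=\sum_l z^{l-m}\,\tau_l .
\end{equation}
Correspondences act from the first factor to the second. So $\tau_l$ maps
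$H^{i,j}$ to $H^{i-l,j-l}$. Let $\G\subset\C^*$ be the group of $p$-th
roots of unity.

\begin{tm}\label{loc}
Let $p$ be good for $X$. Assume:
\begin{enumerate}
\item[(i)] no point of $M$ has an automorphism of order $p$,
\item[(ii)] every point of $|M|$ fixed by $\G$ is fixed by $\C^*$.
\end{enumerate}
If $(p-1)\,i<m$, then all eigenvalues of $\tau_0$ on $H^{i,j}$ have positive
$p$-adic valuation.
\end{tm}

The set of good primes depends only on $X$. In the application, $M$ will vary
with $p$, and $m$ will be proportional to $p$.

\section{\bf Cycles on cyclic products}\label{cyclic}

Let $p$ be good for $X$. Let $\oh^\flat$ be the tilt of the ring of integers
of $\C_p$. It is a valuation ring of characteristic $p$, with fraction
field $\C_p^\flat$. Fix a compatible system $\varepsilon\in\oh^\flat$ of
primitive $p$-power roots of unity. We use it to trivialize Tate twists, and set
$\mu=\varepsilon-1$.

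Let $\Y$ be smooth and projective over the integers of a finite extension of
$K$, with geometric generic fiber $Y$. Define
$$D(\Y)=R\Gamma_{\Ainf}(\Y_{\oh_{\C_p}})\otimes^L_{\Ainf}\oh^\flat .$$
Three known properties will be used.

\begin{enumerate}
\item[(A)] $D(\Y)$ is a perfect complex of $\oh^\flat$-modules. It is
functorially an $E_\infty$-algebra and satisfies \'etale descent. Its reduction
modulo the maximal ideal is the de Rham cohomology of the geometric special
fiber \cite{BMS1}, \cite{BS}. The K\"unneth formula for $D$ follows by
Nakayama's lemma.

\item[(B)] There is a functorial multiplicative isomorphism
$$D(\Y)[1/\mu]\cong R\Gamma(Y,\F_p)\otimes\C_p^\flat .$$
Under it, the Frobenius $\varphi$ becomes
$v\otimes\lambda\mapsto v\otimes\lambda^p$ \cite[Theorem 1.8]{BMS1}.

\item[(C)] Let $\Lambda$ be a lattice in a crystalline representation of
$\mathrm{Gal}(\overline K/K)$ whose Hodge filtration has jumps
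$i_1,\ldots,i_h\in[0,n]$, counted with multiplicity. The Kisin module of
$\Lambda$ defines a $\varphi$-stable $\oh^\flat$-lattice
$$\cM(\Lambda)\subset\Lambda\otimes\C_p^\flat,$$
functorial in $\Lambda$. The matrix of $\varphi$ on $\cM(\Lambda)$ has elementary
divisors $\mu^{(p-1)i_1},\ldots,\mu^{(p-1)i_h}$. Moreover, $H^a(D(\X))$ is free
and is identified by (B) with $\cM^a=\cM(H^a(X,\Z_p))$.
\end{enumerate}

For the last assertion of (C), see \cite[\S4.4 and \S14]{BMS1}. The elementary
divisors are given by \cite[Theorem 4.1]{GLS}. For $K$ unramified and weights
in $[0,p]$, that theorem writes the Frobenius of the Kisin module as
$\mathrm{diag}(E(u)^{i_s})$ times invertible matrices on both sides. The
Eisenstein polynomial $E(u)$ maps to a unit times $\varphi(\mu)/\mu=\mu^{p-1}$.
In top degree, (C) gives
\begin{equation}\label{top}
\cM^{2n}=\mu^n\,\oh^\flat\cdot[\pt].
\end{equation}

Let $\G$ act on $X^p\times X$ by cyclically permuting the first $p$ factors.
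On models over $W$, we regard $\G$ as a constant group. Let $\pi$ be the
projection to the last factor. Let $t\in H^2(B\G,\F_p)$ be the image of $z$.
A class $v\in H^a(X,\F_p)$ has an equivariant power
$v^{\otimes p}\in H^{pa}_\G(X^p,\F_p)$.

Let $\zeta\in A^\G_{n+m}(X^p\times X)\otimes\F_p$ be an equivariant cycle
\cite{EG1}. The class
$$\pi_*(\zeta\cup v^{\otimes p})\in H^*(X,\F_p)\otimes H^*(B\G,\F_p)$$
has degree $pa-2m$. Write its component in $H^a(X,\F_p)\otimes H^*(B\G,\F_p)$ as
$$\zeta_a(v)\; t^{(p-1)a/2-m},$$
with $\zeta_a=0$ if the exponent is negative. The power operation is additive
modulo transfers from the trivial subgroup. These are annihilated by $\pi_*$,
since $\G$ acts trivially on the last factor. Hence $\zeta_a$ is an
endomorphism of $H^a(X,\F_p)$. We extend it $\C_p^\flat$-linearly.

\begin{pr}\label{key}
$\zeta_a(\varphi(\cM^a))\subset \mu^m\cM^a$.
\end{pr}

\begin{proof}
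Let $D=D(\X)$, and let $x\in\cM^a$. View $x$ as a map $\oh^\flat[-a]\to D$.
Since $p$ is odd, the $p$-th tensor power of this map is a class
$x^{\otimes p}\in H^{pa}(\G,D^{\otimes p})$. The cycle $\zeta$ has codimension
$pn-m$. By Lemma \ref{lift} of Appendix B, $\mu^{pn-m}\zeta$ is the image of a
class in $H^*(\G,D^{\otimes p}\otimes D)$. So the same is true of
$\mu^{pn-m}\zeta\cup x^{\otimes p}$.

Truncation to the top cohomology is an equivariant map
$$D^{\otimes p}\to(\cM^{2n})^{\otimes p}[-2pn],$$
and $\G$ acts trivially on the target. After inverting $\mu$, this map is
integration over $X^p$. By (\ref{top}),
\begin{equation}\label{incl}
\mu^{pn-m}\,\pi_*(\zeta\cup x^{\otimes p})\ \in\
\mu^{pn}\,\cM^*\otimes_{\F_p} H^*(B\G,\F_p).
\end{equation}
Now write $x=\sum v_s\otimes\lambda_s$ with $v_s\in H^a(X,\F_p)$ and
$\lambda_s\in\C_p^\flat$. After inverting $\mu$, we have
$x^{\otimes p}=\sum v_s^{\otimes p}\otimes\lambda_s^p$ modulo transfers.
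The coefficient of $t^{(p-1)a/2-m}$ in $\pi_*(\zeta\cup x^{\otimes p})$ is
therefore $\zeta_a(\varphi(x))$. The Proposition follows from (\ref{incl}).
\end{proof}

\section{\bf Proof of Theorem \ref{loc}}\label{proof}

We first construct a cycle $\zeta$ for which $\zeta_a$ is a unit multiple of
$\tau_0$ modulo $p$. In this section, Chow groups have coefficients in
$\Z_{(p)}$. By (i) and Lemma \ref{integral} of Appendix A, the push-forward of
$[M]^{\vir}$ to the coarse space is the image of a class
$$\alpha\in A^{\C^*}_{n+m}(|M|).$$

Let $F\subset|M|$ be the fixed locus. By (ii), the stabilizer of a point
outside $F$ is finite of order prime to $p$. The complement of $F$ is stratified
by invariant pieces of the form $\C^*\times Z$, where $\C^*$ acts on the
first factor with a weight $w$ prime to $p$. On such a piece, $wz=0$. By
excision, a power of $z$ annihilates $A_*^{\C^*}(|M|\setminus F)$. Hence
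\begin{equation}\label{conc}
z^N\alpha=\iota_*\gamma,\qquad \gamma\in A_*(F)[z],
\end{equation}
for some $N$. Over $\Q$, the map $\iota_*$ is injective after inverting $z$
\cite{EG2}. Comparison with (\ref{gp}) shows
\begin{equation}\label{gam}
(f_1,f_0)_*\gamma=\sum_l z^{N+l-m}\,\tau_l
\end{equation}
over $\Q$. We now take (\ref{gam}) as the definition of cycles $\tau_l$ with
coefficients in $\Z_{(p)}$.

Next, restrict the action to $\G$. Let $V\subset|M|$ be the intersection of
the $\G$-translates of $|U|$. It is a $\G$-invariant neighborhood of $F$. The
morphism
$$V\to X^p\times X,\qquad y\mapsto\big((f_1(\omega y))_{\omega\in\G},\ f_0(y)\big)$$
is $\G$-equivariant. Let $\Gamma\subset|M|\times X^p\times X$ be the closure of its
graph. Then $V$ is open in $\Gamma$. By (ii), $\G$ acts freely on
$\Gamma\setminus V$.

Choose any extension $\widetilde\alpha\in A^\G_{n+m}(\Gamma)$ of $\alpha|_V$.
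Let $\zeta$ be its push-forward to $X^p\times X$. By (\ref{conc}), the class
$z^N\widetilde\alpha-\iota_*\gamma$ is supported on $\Gamma\setminus V$. The
equivariant Chow groups of a free action vanish in negative dimensions, so
this class is annihilated by a power of $z$. For large $N'$, we obtain
\begin{equation}\label{zeta}
z^{N'}\zeta=(\Delta\times\mathrm{id})_*\sum_l z^{N'+l-m}\,\tau_l,
\end{equation}
where $\Delta:X\to X^p$ is the diagonal.

The restriction $\Delta^*v^{\otimes p}$ is the total Steenrod power of $v$
\cite[Chapter VII]{SE}. The Bockstein vanishes because $H^*(X,\Z_p)$ is torsion
free. The reduced powers of positive degree vanish because $p-1>n$. So
$$\Delta^*v^{\otimes p}=u_a\, t^{(p-1)a/2}\,v,\qquad u_a\in\F_p^*,$$
for $v\in H^a(X,\F_p)$. Multiplication by $t$ is injective on
$H^*(X,\F_p)\otimes H^*(B\G,\F_p)$. Equation (\ref{zeta}) and the projection
formula now yield $\zeta_a=u_a\tau_0$ on $H^a(X,\F_p)$. By Proposition \ref{key},
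\begin{equation}\label{div}
\tau_0(\varphi(\cM^a))\subset\mu^m\cM^a .
\end{equation}

It remains to pass to Hodge numbers. The algebraic classes span a
subrepresentation of $H^{2n}(X\times X,\Q_p(n))$ which is crystalline with
finite image, and hence unramified. After an unramified extension of $K$, the
operator $\tau_0$ therefore commutes with the Galois action. Let
$$H^a(X,\Z_p)=\Lambda_1\oplus\Lambda_0$$
be the decomposition with $\tau_0$ invertible on $\Lambda_1$ and nilpotent
on $\Lambda_0/p$. Both summands are Galois stable. By the functoriality in (C),
$\cM^a=\cM(\Lambda_1)\oplus\cM(\Lambda_0)$, and $\tau_0$ is an automorphism of
$\cM(\Lambda_1)$.

By (\ref{div}), $\varphi$ is divisible by $\mu^m$ on $\cM(\Lambda_1)$.
By (C), every jump $i$ of the Hodge filtration of $\Lambda_1$
satisfies $(p-1)i\geq m$. The de Rham comparison isomorphism is compatible with
correspondences. Under it, $\Lambda_1$ corresponds to the part of
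$H^a_{\mathrm{dR}}(X)$ on which the eigenvalues of $\tau_0$ are units. This part
has no component of type $(i,a-i)$ with $(p-1)i<m$. Theorem \ref{loc} is proven.
\qed

\section{\bf The quantum period modulo $p$}\label{period}

Let $X$ be Fano with $-K_X=rH$. We write $\M_{0,l}(X,k)$ for the space of
stable maps of $H$-degree $k$. Consider genus 0, one-pointed stable maps
$$(f,h):(C,x)\to X\times\proj^1$$
of bidegree $(k,1)$. Let $M$ be the stack of those with $h(x)=0$. It has virtual
dimension $n+m$, where $m=rk$. Its obstruction theory is given by
$R\Gamma(C,f^*T_X)$ relative to the nonsingular stack of triples $(C,x,h)$.
The torus acts on $\proj^1$ with tangent weight $z$ at $0$. The embedding and the
resolution required in Section \ref{state} are obtained as in
\cite[Appendices A and B]{GP}.

Let $f_0$ be evaluation at $x$. Let $U$ be the open set where $h^{-1}(1)$ is a
single point, and let $f_1$ be evaluation at that point. The component of $C$
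which dominates $\proj^1$ will be called {\em horizontal}. A map is $\C^*$-fixed
exactly when $f$ contracts the horizontal component and all other components
lie over $0$ and $\infty$. In particular, $U$ contains the fixed locus.

\begin{lm}\label{free}
If $k<p$, then $M$ satisfies conditions (i) and (ii) of Theorem \ref{loc}.
The stack $\M_{0,1}(X,k)$ satisfies (i), and $g_k\in\Z_{(p)}$.
\end{lm}

\begin{proof}
Let $\sigma$ be an automorphism of $(C,x)$ of $p$-power order with $f\sigma=f$.
Let $C_1$ be a component not contracted by $f$. If $\sigma$ moves $C_1$, or acts
nontrivially on $C_1$, then the degree of $f$ is at least $p$. So $\sigma$ is
the identity on every such component.

For (i), suppose also $h\sigma=h$. Root the dual tree of $C$ at the horizontal
component, on which $\sigma$ is the identity. By stability, $f$ contracts no
other leaf. So $\sigma$ preserves all components and fixes all nodes.
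Each remaining component has three special points, and $\sigma=1$. For
$\M_{0,1}(X,k)$, use the marked component as the root. The integrality of $g_k$
then follows from Lemma \ref{integral}.

For (ii), let $[f,h]$ be fixed by $\G$. There is then an automorphism $\sigma$
of finite order with $f\sigma=f$ and $h\sigma=\omega h$, where $\omega$ generates
$\G$. After replacing $\sigma$ by a power prime to $p$, its order is a power
of $p$. All components not contracted by $f$ are fixed pointwise, and so lie over
$0$ or $\infty$. The map is therefore $\C^*$-fixed.
\end{proof}

The fixed loci are the products $\M_{0,2}(X,k_1)\times_X\M_{0,1}(X,k_2)$ with
$k_1+k_2=k$, where a factor of degree 0 is replaced by $X$. The virtual normal
bundles are found as in \cite{Gi}, \cite{GP}. Smoothing the node over $0$
contributes $z-\psi_2$. Smoothing the node over $\infty$ and moving its
image in $\proj^1$ contribute $(-z-\psi)(-z)$. Set $S_0=\mathrm{id}$ and $J_0=1$.
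For $k>0$, set
$$S_k(v)=\ev_{1*}\Big(\frac{\ev_2^*v}{z-\psi_2}\cap[\M_{0,2}(X,k)]^{\vir}\Big),
\qquad
J_k=\ev_*\Big(\frac{[\M_{0,1}(X,k)]^{\vir}}{z(z+\psi)}\Big).$$
Equation (\ref{tau}) becomes
\begin{equation}\label{graph}
\sum_l z^{l-m}\tau_l(v)=\sum_{k_1+k_2=k}S_{k_1}(v\cup J_{k_2}).
\end{equation}

\begin{pr}\label{vanish}
Suppose $H^{i,j}\neq0$, $H^{i-1,j-1}=0$, and
$$n+2-r\leq i+j\leq n.$$
Then, for every good prime $p$,
$$g_k\equiv0\pmod p\qquad\text{for}\quad \frac{i\,(p-1)}{r}<k<p .$$
\end{pr}

\begin{proof}
Let $B=\bigoplus_l H^{i+l,j+l}$. Algebraic correspondences preserve $B$.
By hard Lefschetz, the summands vanish unless $0\leq l\leq n-i-j$, and
$n-i-j\leq r-2$.

Write small quantum multiplication by $H$ as $\sum_{d\geq0}q^dA_d$. Here $A_0$
is the cup product. For $d>0$, the operator $A_d$ is an algebraic correspondence
which lowers $l$ by $rd-1\geq r-1$. Hence $A_d$ vanishes on $B$. The quantum
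differential equation \cite{Gi} is
$$dz\,S_d+S_dA_0=\sum_{d_1+d_2=d}A_{d_1}S_{d_2}.$$
On $B$, it reduces to $dz\,S_d=[A_0,S_d]$. Since $A_0$ is nilpotent, $S_d$
vanishes on $B$ for $d>0$.

For $v\in B$, the right side of (\ref{graph}) is thus $v\cup J_k$. The component
of $J_k$ in $H^0(X)$ is $(-z)^{-m}g_k$. So $\tau_0$ acts on $H^{i,j}$ by the
scalar $(-1)^mg_k$. Now apply Lemma \ref{free} and Theorem \ref{loc}.
\end{proof}

For the intersection of two quadrics in $\proj^5$, we have $r=2$ and
$H^{1,2}\neq0$. The coefficients are $g_k=(2k)!^2/k!^6$. For $k<p$, they are
divisible by $p$ in exactly the range of Proposition \ref{vanish}.

\section{\bf Coniveau calculations}\label{calc}

We assume $r\geq2$, since all our results follow from Kodaira vanishing when
$r=1$. Set $z=1$. The section $\sum q^kS_k(\pt)$ is horizontal for the quantum
connection, and $\Pi$ is its pairing with $1$. So the differential module of
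(\ref{ode}) is a subquotient of the dual of the quantum connection.

At $q=\infty$, in the variable $q^{1/r}$, the quantum connection splits formally
into blocks indexed by the eigenvalues of $\sum A_d$. The rank of a block is the
multiplicity of the eigenvalue. The blocks with nonzero eigenvalue are purely
irregular. By \cite[Theorem 1.3]{Ch}, the zero block is regular with
quasi-unipotent monodromy. Hence the exponents of $X$ are rational. Their number
is at most the rank of the zero block.

Let $N$ be a common denominator of the exponents. Define $\delta=\delta(X)$ to
be the largest number in $(0,1]$ with the following property: for some integer
$u$ prime to $N$, the fractional part of $u\rho$ is at least $\delta$ for every
nonintegral exponent $\rho$. Taking $u=1$ shows $\delta\geq1/b$.

\begin{lm}\label{gap}
There is a constant $A$ such that the following holds for infinitely many
primes $p$. Among any $A$ consecutive integers in $[0,\delta p)$, there is
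a $k$ with $g_k\not\equiv0\pmod p$.
\end{lm}

\begin{proof}
By Proposition \ref{infinite} of Appendix C, $\Pi$ is not a polynomial. Choose
$k_0$ with $g_{k_0}\neq0$ and $k_0>|\rho|$ for all exponents $\rho$. Let
$A=k_0+S+1$. Let $p$ be a large prime with $up\equiv-1\pmod N$.

Suppose $g_k$ vanishes modulo $p$ on $A$ consecutive integers in
$[0,\delta p)$. Since $g_{k_0}$ is a unit, there is a $k\geq k_0$ with
$$k+A<\delta p,\qquad g_k\not\equiv0,\qquad
g_{k+1}\equiv\cdots\equiv g_{k+A}\equiv0 \pmod p.$$
Apply (\ref{ode}) to $\Pi$ and take the coefficient of $q^{k+S}$. We find
$P_S(k)\equiv0$. So $k\equiv\rho\pmod p$ for an exponent $\rho$. The number
$(k-\rho)/p$ is positive and lies in $\frac1N\Z$. By the choice of $p$, it is
congruent to $u\rho$ modulo $\Z$. Hence $(k-\rho)/p\geq\delta$, and
$k>\delta p-k_0$. This contradicts $k+A<\delta p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
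Fix $w>0$ such that some $H^{i,i+w}$ is nonzero, and take the smallest such $i$.
By hard Lefschetz, $2i+w\leq n$. If $2i+w\geq n+2-r$, Proposition \ref{vanish}
and Lemma \ref{gap} give $i(p-1)\geq r(\delta p-A)$ for infinitely many $p$.
We conclude:
\begin{equation}\label{alt}
2i+w\leq n+1-r\qquad\text{or}\qquad i\geq\delta r\geq r/b .
\end{equation}
The hypothesis of (a) excludes the first case, and (a) follows by Hodge
symmetry. For (b), the second case gives $w\leq n-2r/b$. The first gives
$w\leq n-1-r$, because $i\geq1$ by Kodaira vanishing.
\end{proof}

\begin{proof}[Proof of the Corollary]
If $a$ is odd or $a\geq2c$, all Hodge types $(i,j)$ in $H^a(X)$ have $i\geq c$.
By the crystalline comparison theorem, the Newton polygon of the reduction lies
above the Hodge polygon of $X$. The Frobenius eigenvalues on $H^a$ are the roots
of a monic integral polynomial \cite{KM}. So they are divisible by $Q^c$ as
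algebraic integers. The remaining groups $H^{2i}$, for $i<c$, are spanned by
powers of $K_X$ and have eigenvalue $Q^i$. The trace formula gives the congruence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coindex}]
We take $C\leq1/2$. If $r\leq e+1$, the claim concerns only $i=0$ and is
Kodaira vanishing. So assume $r>e+1$, or equivalently $e<n/2$.

For $d>0$, the image of $A_d$ lies in cohomological degrees at most $2e<n$.
The powers of $H$ therefore span a subconnection of rank $n+1$, which contains
the horizontal section defining $\Pi$. If this subconnection were regular at
infinity, $\Pi$ would be an entire function of moderate growth, contrary to
Proposition \ref{infinite}. So it has a nonzero eigenvalue. By the grading, the
eigenvalues are permuted by the $r$-th roots of unity. The zero block thus has
rank at most $n+1-r$. Hence $X$ has at most $e$ exponents.

Let $\rho$ be an exponent with denominator $b'>1$, and let $0<\eta<1$. As $u$
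runs over the units modulo $N$, the fractional part of $u\rho$ is equidistributed
among the reduced fractions with denominator $b'$. If $b'\leq1/\eta$, none of
these lies in $(0,\eta)$. Otherwise, by inclusion-exclusion, the proportion
in $(0,\eta)$ is at most
$$\eta+\frac{2^{\nu(b')}}{\phi(b')}\ \leq\ C'\eta^{1/(1+\epsilon)}.$$
Here $\nu$ counts prime factors, $\phi$ is Euler's function, and $C'\geq 1$
depends only on $\epsilon$. For $\eta=(2C'e)^{-1-\epsilon}$, the proportion is at
most $1/2e$. Some $u$ then works for all the exponents at once, so
$\delta\geq\eta$. The Theorem follows from (\ref{alt}).
\end{proof}

We end with a family of examples. Let $Y$ be Fano with $-K_Y=r_YH$ and
$h^{i,j}(Y)=0$ for $i\neq j$. Let $X\subset Y$ be a nonsingular complete
intersection of divisors in $|d_1H|,\ldots,|d_lH|$, with
$r=r_Y-\sum d_s\geq2$. The hypothesis of Theorem \ref{main}(a) holds by the
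Lefschetz theorem. By quantum Lefschetz \cite{CG},
$$g_k(X)=g_k(Y)\,\prod_s(d_sk)!\,.$$
Apply Lemma \ref{gap} to $Y$ and Proposition \ref{vanish} to $X$. We find
$h^{i,j}(X)=0$ for $i\neq j$ and
$$i<r\cdot\min\Big(\delta(Y),\ \frac1{\max d_s}\Big).$$

If quantum multiplication by $H$ is invertible on $Y$, there are no exponents
and $\delta(Y)=1$. The bound is then $r/\max d_s$, as for projective
space. The Grassmannian $\mathrm{Gr}(a,N)$ has this property when no $a$ distinct
$N$-th roots of unity sum to zero. For a hyperplane section of
$\mathrm{Gr}(3,10)$, the bound is $9$. It is attained, since $h^{9,11}=1$ \cite{DV}.

\appendix

\section{\bf Integrality of virtual classes}

Call a rational Chow class on a stack {\em $p$-integral} if it is represented
by a cycle with coefficients in $\Z_{(p)}$.

\begin{lm}\label{integral}
Let $M$ be a separated Deligne-Mumford stack of finite type over $\C$ whose
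automorphism groups have order prime to $p$. Let $E$ be a vector bundle on $M$.
Then intersection with the zero section of $E$ preserves $p$-integrality, and
so does push-forward to the coarse space.
\end{lm}

\begin{proof}
Push-forward divides each term of a cycle by the order of an automorphism group.
This proves the second claim. For the first, we show that every cycle on $E$ is
rationally equivalent over $\Z_{(p)}$ to the pull-back of a cycle on $M$. By
excision and Noetherian induction, $M$ may be replaced by a nonempty open
substack.

By \cite[6.1.1]{LM}, we may assume $M=[Z/\Gamma]$ with $Z$ affine and
$\Gamma$ finite. A Sylow $p$-subgroup $P\subset\Gamma$ acts freely on $Z$. So the
scheme $Z/P$ is a finite \'etale cover of $M$ of degree prime to $p$. Pull the
cycle back to this cover, use the statement for schemes, push forward, and divide
by the degree.
\end{proof}

The virtual class is the intersection of a cone with the zero section of a
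bundle, and so is $p$-integral. First Chern classes and Gysin maps of regular
embeddings preserve $p$-integrality for the same reason. For equivariant classes,
apply the Lemma to $[M\times(\C^N\setminus0)/\C^*]$. This stack has the same
automorphism groups as $M$.

\section{\bf Equivariant cycle classes}

We use the notation of Section \ref{cyclic}.

\begin{lm}\label{lift}
Let $\Y$ be a smooth projective $W$-scheme with a $\G$-action. Let
$\zeta\in H^{2c}_\G(Y,\F_p)$ be the class of an equivariant cycle of
codimension $c$. Then $\mu^c\zeta$ lies in the image of
$$H^{2c}(\G,D(\Y))\to H^{2c}_\G(Y,\F_p)\otimes\C_p^\flat .$$
\end{lm}

\begin{proof}
We first prove the statement without the group action. By specialization, the
cycle may be assumed to be defined over a finite extension of $K$. Extend the
base to the integers of that field, and let $j$ be the inclusion of the generic
fiber. The closure of the cycle defines a class in
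$H^{2c}(\Y_{\text{\'et}},\Z/p(c))$, where $\Z(c)$ is Bloch's complex.

By \cite{Ge}, $\Z/p(c)$ has no cohomology sheaves above degree $c$, and it
restricts to the \'etale sheaf $\F_p(c)$ on the generic fiber. So the \'etale
cycle class lifts to $\tau^{\leq c}Rj_*\F_p(c)$. It therefore lifts to the
truncated nearby cycles over $\oh_{\C_p}$. By \cite[Theorem 10.1]{BMS2} (see also
\cite[Theorem 1.2]{Mo}), there is a map
$$\tau^{\leq c}R\Psi\,\F_p(c)\to A\Omega\{c\}/p$$
compatible with the \'etale comparison. The twist is
$A\Omega\{c\}=\mu^{-c}A\Omega(c)$. Taking cohomology proves the nonequivariant
statement.

For the equivariant statement, we use the Godeaux-Serre construction \cite{Sr}.
Let $\proj$ be the projectivization of a large multiple of the regular
representation $W[\G]$. After an unramified extension, there is a smooth complete
intersection $\mathcal E\subset\proj$ of invariant hypersurfaces on which $\G$ acts
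freely. Its equations are found on the special fiber by Bertini's theorem and
then lifted to invariant forms. We may take the dimension $d$ of $\mathcal E$
much larger than $2c$.

Restriction from $\proj$ to $\mathcal E$ is an isomorphism on the de Rham
cohomology of the special fibers in degrees below $d$ \cite{D}. By (A), the cone
of $D(\proj)\to D(\mathcal E)$ is represented by free modules in degrees at least
$d-1$. K\"unneth and \'etale descent then give
$$H^{2c}(\G,D(\Y\times\proj))\cong H^{2c}(\G,D(\Y\times\mathcal E))
=H^{2c}\big(D((\Y\times\mathcal E)/\G)\big).$$
The quotient on the right is smooth and projective, and the pull-back of $\zeta$
to its generic fiber is algebraic. By the first part, the pull-back of
$\mu^c\zeta$ lifts to the group on the left. Restrict this lift along a
$\G$-fixed section of $\proj$.
\end{proof}

\section{\bf Multiple covers of minimal curves}

\begin{pr}\label{infinite}
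If $X$ is Fano with $r\geq2$, then $\Pi$ is not a polynomial.
\end{pr}

\begin{proof}
The argument uses the poles of $K$-theoretic invariants at roots of unity,
as studied in \cite{GT}. Let $x\in X$ be very general, so all rational curves
through $x$ are free. Let $m_0=rk_0$ be the least anticanonical degree of such a
curve. The fiber of $\M_{0,1}(X,k_0)$ over $x$ is nonsingular and projective, and
consists of birational maps from $\proj^1$. Its cotangent line is ample, since
the tangent map to $\proj(T_xX)$ is a finite morphism \cite{Ke}. So $g_{k_0}$ is a
positive integer. We will show $g_{pk_0}\neq0$ for every prime $p$ not dividing
$g_{k_0}$.

Let $m=pm_0$. Let $L$ be the cotangent line on $\M_{0,1}(X,pk_0)$, and define
$$Z(y)=\sum_{l\geq0}\chi\big(\oh^{\vir}\otimes L^l\otimes\ev^*[\oh_x]\big)\,y^l
\ \in\ \Z[[y]].$$
The virtual Kawasaki formula \cite{T} expresses $Z$ as a sum of rational functions
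over the components $I$ of the inertia stack. Let $n+d_I$ be the virtual dimension
of $I$, and let $\lambda_I$ be the eigenvalue of the automorphism on $L$. The only
pole contributed by $I$ is at $\lambda_I^{-1}$, and it has order at most $d_I+1$.
The coefficient of $(1-\lambda_Iy)^{-d_I-1}$ is
\begin{equation}\label{kaw}
\frac{1}{\prod(1-\nu)}\int_{[I]^{\vir}}\psi^{d_I}\,\ev^*(\pt).
\end{equation}
The product is over the eigenvalues $\nu$ on the virtual conormal bundle, with
their virtual multiplicities. For the identity sector, $d_I=m-2$ and
(\ref{kaw}) is $g_{pk_0}$.

We claim $d_I<m-2$ for all other sectors. Let $\sigma\neq1$ be an automorphism of
a stable map, and root the dual tree at the marking. Call a component
{\em rotated} if its stabilizer in $\langle\sigma\rangle$ acts nontrivially on it.
Let $s\geq1$ be the number of orbits of rotated components. Let $m'$ be the
anticanonical degree of the quotient map.

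The invariant part of $\chi(f^*T_X)$ has rank $n+m'$. Next consider the invariant
deformations of the pointed domain, less its invariant automorphisms. An orbit of
nodes contributes at most 1. An orbit of components with $c$ orbits of children
contributes $c-2$ if it is not rotated, and at most $c-1$ if it is. Summing over
the quotient tree gives $d_I\leq m'+s-2$.

By stability, a rotated component is either noncontracted or carries a free orbit
of branches of positive degree. Form the quotient one rotation at a time, moving
away from the root. Each of the $s$ steps lowers the degree by a positive multiple
of $r$. So $m'\leq m-rs$, and the claim follows.

Now suppose the marking maps to $x$ and the order $w$ of $\lambda_I$ is divisible
by $p$. The marked component either covers a curve through $x$ at least $w$
times, or is contracted and carries $w$ branches through $x$. Since $m=pm_0$, we
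must have $w=p$. The map is then the cyclic $p$-fold cover of a point of
$\M_{0,2}(X,k_0)$, branched at the two markings.

Fix a primitive $p$-th root of unity $\omega$, and let $I$ be the union of the
sectors with $\lambda_I=\omega$. Over $x$, it is unobstructed of dimension
$d_I=m_0-1$. It has degree $1/p$ over the fiber of $\M_{0,2}(X,k_0)$, and
$\psi=\psi_1/p$. By the string equation, the integral in (\ref{kaw}) is
$p^{-m_0}g_{k_0}$. Each nontrivial character occurs $m_0$ times in $\chi(f^*T_X)$.
One nontrivial character occurs, once, in the automorphisms of the pointed
domain. So (\ref{kaw}) equals
$$(1-\omega^{\pm1})\,p^{-2m_0}g_{k_0}.$$
Its $(1-\omega)$-adic valuation is $1-2m_0(p-1)$.

Suppose $g_{pk_0}=0$. The pole of $Z$ at $1$ then has order at most $m-2$, and
$$Z(y)=\frac{Z_1(y)}{(1-y)^{m-2}\,\Phi_p(y)^{m_0}\,Z_2(y)},\qquad Z_1\in\Z[y].$$
Here $\Phi_p$ is the $p$-th cyclotomic polynomial, and $Z_2$ is a product of
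cyclotomic polynomials of orders greater than 1 and prime to $p$. The value
$Z_2(\omega^{-1})$ is a $p$-adic unit. So the coefficient of $(1-\omega y)^{-m_0}$
has valuation at least
$$-(m-2)-m_0(p-2)=2-2m_0(p-1).$$
This contradicts the valuation found above.
\end{proof}

\end{document}
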